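\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\def\Um{\operatorname{Um}}
\def\GL{\operatorname{GL}}
\def\E{\operatorname{E}}
\def\sr{\operatorname{sr}}
\def\height{\operatorname{ht}}
\def\inte{\operatorname{int}}
\def\Ann{\operatorname{Ann}}
\def\fib{\operatorname{fib}}
\def\hocolim{\operatorname*{hocolim}}
\def\B{\mathrm B}
\def\be{\mathbf e}
\def\bv{\mathbf v}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\pp{\mathfrak p}
\def\qq{\mathfrak q}
\def\fb{\mathfrak b}
\def\nn{\mathfrak n}
\let\phi=\varphi
\let\epsilon=\varepsilon

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Unimodular rows over graded and binomial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

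\begin{abstract}
Let $R$ be a commutative Noetherian ring of dimension $d$ and $A$ be a commutative $R$-algebra defined by binomials with arbitrary coefficients. We show that the elementary action on unimodular $n$-rows over $A$ is transitive for $n\ge\max(d,1)+2$, and that the groups $K_{i,n}(A)$, $i\ge1$, stabilize as they do for rings of dimension $\max(d,1)$. This follows from a theorem on arbitrary algebras graded by an abelian group, in which the Krull dimension is replaced by the dimension of the base plus the complexity of the grading.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

For a commutative ring $A$, let $\Um_n(A)$ be the set of $n$-rows whose entries generate the unit ideal. If $A$ is Noetherian of dimension $d$, the elementary group $\E_n(A)$ has a single orbit on $\Um_n(A)$ once $n\ge d+2$. In higher degrees, Suslin showed that Volodin's groups $K_{i,n}(A)$ do not depend on $n$ once $n\ge d+i+1$ \cite{Suslin-Stability}. Gubeladze proved that, in the statement on rows, the dimension of the monoid ring $R[M]$ of a cancellative monoid can be replaced by $\max(\dim R,1)$ \cite[Theorem 1.1]{Gub}. We show that the grading alone is responsible for this drop, and that the drop occurs in all degrees.

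Let $R$ be Noetherian and $A$ be an $R$-algebra, graded by an abelian group, with $R$ in degree $0$. No finiteness is assumed for $A$. For a prime $\qq\subset A$ over $\pp\subset R$, let $K(\qq)$ be the subfield of the residue field $\kappa(\qq)$ generated by the ratios of homogeneous elements of equal degree. Put
$$
c(\qq)=\operatorname{trdeg}_{\kappa(\pp)}K(\qq),\qquad
\delta(\qq)=\max(\dim R/\pp,1)+c(\qq),\qquad
\delta(A)=\sup_\qq\delta(\qq).
$$
Only the minimal primes matter (Lemma \ref{delta}). The main result is

\begin{theorem}\label{main}
Let $A$ be a graded $R$-algebra as above, with $\delta=\delta(A)<\infty$.
\begin{enumerate}[\rm(a)]
\item $\E_n(A)$ acts transitively on $\Um_n(A)$ for $n\ge\delta+2$.
\item For every $i\ge1$, the map $K_{i,n}(A)\to K_{i,n+1}(A)$ is surjective for $n\ge\delta+i$ and bijective for $n\ge\delta+i+1$.
\end{enumerate}
\end{theorem}

The ring $R[M]$, graded by the group of differences of $M$, has $\delta=\max(\dim R,1)$. So (a) contains Gubeladze's theorem with the same bound.

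Call an $R$-algebra \emph{binomial} if it is the quotient of a polynomial ring over $R$, in any set of variables, by polynomials with at most two terms. The coefficients are arbitrary elements of $R$, and the algebra need not carry a nontrivial grading.

\begin{theorem}\label{binomial}
If $R$ is Noetherian of dimension $d$, then {\rm(a)} and {\rm(b)} hold for every binomial $R$-algebra, with $\delta=\max(d,1)$.
\end{theorem}

One cannot allow three terms, because every algebra has a presentation by trinomials. For $d\ge1$ the bounds are optimal (Remark \ref{sharp}).

For Laurent polynomial rings, (a) and the case $i=1$ of (b) are due to Suslin \cite{Suslin-Linear}. Tulenbaev treated $K_2$ of polynomial rings \cite{Tulen}. The recent paper \cite{Bhaumik} studies $K_2$-stability over Laurent polynomial rings and leaves monoid rings as a question. For the state of injective $K_1$-stability over monoid rings, see \cite{BM}. Transitivity and cancellation are also known for monoid rings over certain overrings of polynomial rings \cite{MK}, for Rees algebras of one ideal \cite{RS}, and for Rees-like algebras \cite{BS}.

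Here are some consequences. Every subalgebra of $R[t_1^{\pm1},\ldots,t_r^{\pm1}]$ generated by terms $at^u$ has $\delta\le\max(\dim R,1)$. This covers the ordinary, extended and symbolic multi-Rees algebras of any number of ideals. For an affine variety over a field with a split torus action, we can take for $R$ the ring of invariants. Then $\delta$ is the codimension of a general orbit when $\dim R>0$, and one more when $\dim R=0$. For all these algebras, projective modules of rank $>\delta$ are cancellative (Corollary \ref{cancellation}). Finally, the monoid ring of any commutative monoid is binomial. So Theorem \ref{binomial} covers the question that closes \cite{Gub}, as well as the stabilization of higher $K$-groups of monoid rings discussed in \cite[Conjecture 2.4]{HHA}.

The proof has two halves. The first establishes patching for the space of elementary reductions of a row. It rests on a homotopical form of Voronetsky's elimination of a root from a Steinberg group \cite{Vor}; for the corresponding patching of Steinberg groups see \cite{Tulen,LSV}. The second half uses Gubeladze's pyramidal descent \cite{Anderson,Gub}, with two changes. We cut the orthant of exponents of a homogeneous generating set, rather than the cone of degrees. And we patch along completions, rather than localizations. The grading provides the induction, and no normality is needed.

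Section \ref{Preliminaries} collects the preliminaries. Sections \ref{Excision}--\ref{Patching} lead to Proposition \ref{rules}, which is all we use of homotopy theory afterwards. Theorem \ref{main} is proved in Sections \ref{Monic} and \ref{Descent}, and Theorem \ref{binomial} in Section \ref{Binomial}.

\medskip\noindent\emph{Notation:} Rings are commutative. The stable rank is $\sr$, normalized so that $\sr=1$ for local rings. The localization of $R[t]$ at the monic polynomials is $R\langle t\rangle$. Rows are written as columns when matrices act on them, and $\be=\be_1$.

\section{Volodin spaces, unimodular rows, gradings}\label{Preliminaries}

\subsection{Connectivity}
Fibres, pullbacks and pushouts of spaces are taken in the homotopy sense. Factorizations of natural transformations are understood in the $\infty$-category of diagrams.

A space is $(-1)$-connected if it is nonempty. A map is \emph{$q$-connected} if its fibres are $(q-1)$-connected. It is a \emph{$q$-equivalence} if its $q$-th Postnikov truncation is an equivalence; for $q=-1$ this says that the source and target are both empty or both nonempty. A square is \emph{$q$-cartesian} if its initial vertex maps to the pullback by a $q$-connected map.

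Homotopy colimits preserve $q$-connected maps and commute with base change. Consider a map of diagrams indexed by the nonempty subsets $I$ of a finite set, ordered by reverse inclusion. If its $I$-th component is $(q-|I|+1)$-connected for all $I$, then the map of homotopy colimits is $q$-connected, by the skeletal filtration.

For a functor $Y$ on the subsets of $N$, and $K\subset N$, put
$$
Y^K(N)=\hocolim_{\emptyset\ne I\subset K}Y(N\setminus I).
$$
For $j\notin K$ we have the pushout
\begin{equation}\label{pushout}
Y^{K\cup j}(N)=Y^K(N)\cup_{Y^K(N\setminus j)}Y(N\setminus j).
\end{equation}

The following is a variant of Quillen's Theorem B.

\begin{lemma}\label{theoremB}
Let $\mathcal C$ be a $q$-connected small category, $q\ge0$, and $\Phi$ be a functor from $\mathcal C$ to spaces, with homotopy colimit $H$. Assume every arrow $\Phi(x)\to\Phi(y)$ induces $(q-1)$-equivalences on the fibres over $H$; for instance, assume it is $q$-connected. Then every $\Phi(x)\to H$ is $q$-connected.
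\end{lemma}

\begin{proof}
Fix a point of $H$. Let $G(x)$ be the fibre of $\Phi(x)$ over it and $\tau G(x)$ be its $(q-1)$-truncation. As $\hocolim G$ is contractible, $\hocolim\tau G$ is $q$-connected. The functor $\tau G$ inverts all arrows, so $\tau G(x)$ is the fibre of $\hocolim\tau G\to\B\mathcal C$. Hence it is $(q-1)$-connected.
\end{proof}

\subsection{Volodin spaces}
Let $L$ be a ring and $N$ a finite set. For a partial order $\omega$ on $N$, let $T^\omega(L)\subset\GL_N(L)$ consist of the matrices $g$ with $(g-1)_{ij}=0$ unless $i<_\omega j$. Put
$$
X_N(L)=\bigcup_\omega\B T^\omega(L)\subset\B\GL_N(L).
$$
The fibre of this inclusion is the \emph{Volodin space} $V_N(L)$. Its simplices are the tuples $(g_0,\ldots,g_p)$ in $\GL_N(L)$ with all $g_a^{-1}g_b$ in one group $T^\omega(L)$. For $N=\{1,\ldots,n\}$ we write $X_n$ and $V_n$. By definition, $K_{i,n}(L)=\pi_{i-1}V_n(L)$.

For $I\subset N$, let $G_I$ be the group of matrices fixing $\be_j$ for all $j\in I$. Deleting the rows and columns in $I$ is a split surjection $G_I\to\GL_{N\setminus I}(L)$. For a subcomplex $Y\subset\B\GL_N(L)$, put $Y^{(I)}=Y\cap\B G_I$.

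\begin{lemma}\label{join}
Let $Y$ be the union of the spaces $\B H$, where $H$ runs over a finite family of subgroups of $\GL_N(L)$, closed under intersection. Assume each $H$ is, as a set, the product of its sets of columns. Then $\bigcup_{j\in K}Y^{(j)}\to Y$ is $(|K|-1)$-connected for $\emptyset\ne K\subset N$.
\end{lemma}

\begin{proof}
It is enough to consider $Y=\B H$. The fibre is $\hocolim_{\emptyset\ne I\subset K}H/(H\cap G_I)$. This is the join of the $|K|$ nonempty sets of columns indexed by $K$.
\end{proof}

\subsection{Unimodular rows}
Let $U_n(L)\to X_n(L)$ be the covering associated with the $\GL_n(L)$-set $\Um_n(L)$. The vector $\be$ gives a lift $X_n(L)^{(1)}\to U_n(L)$. Its fibre over $\bv\in\Um_n(L)$ is the \emph{space of reductions} $F_n(L,\bv)$.

This space is nonempty if and only if $\bv\in\E_n(L)\be$. In that case it is equivalent to $F_n(L):=F_n(L,\be)$. Taking fibres over $\B G_{\{1\}}$, we see that
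$$
F_n(L)\simeq\fib\big(V_{n-1}(L)\to V_n(L)\big).
$$

By \cite[Theorem 4.1]{Suslin-Stability}, the map $K_{i,n}(L)\to K_{i,n+1}(L)$ is surjective for $n\ge\sr L+i-1$ and bijective for $n\ge\sr L+i$. Together with the transitivity on rows of length $>\sr L$, this gives

\begin{theorem}[Suslin]\label{Suslin}
Every $F_n(L,\bv)$ is $(n-\sr L-2)$-connected.
\end{theorem}

The stable rank does not increase in quotients, and is unchanged modulo an ideal in the Jacobson radical. If $L$ is Noetherian and its maximal spectrum is a finite union of subspaces of dimension $\le e$, then $\sr L\le e+1$ \cite[Ch.~V, Theorem 3.5]{Bass}.

\subsection{Gradings}
Dividing the grading group by its torsion changes the fields $K(\qq)$ by algebraic extensions. So it does not change $\delta(A)$.

\begin{lemma}\label{delta}
\begin{enumerate}[\rm(a)]
\item If $\qq'\subset\qq$ then $\delta(\qq)\le\delta(\qq')$. The number $\delta(A)$ does not increase when we pass to a graded subalgebra or a graded quotient, or localize $R$.
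\item Let $E\supset R$ be a $\ZZ^r$-graded domain and $m\in E\setminus\{0\}$ be homogeneous of nonzero degree. Then the $R\langle m\rangle$-algebra $E'=E\otimes_{R[m]}R\langle m\rangle$ has a $\ZZ^{r-1}$-grading with $\delta(E')\le\delta(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\pp'\subset\pp$ be the contractions to $R$. Choose ratios $f_1,\ldots,f_e$, as in the definition of $K(\qq)$, that are algebraically independent over $\kappa(\pp)$. Let $\mathfrak P$ be the contraction of $\qq$ to $(R/\pp')[f_1,\ldots,f_e]\subset(A/\qq')_\qq$. The dimension inequality \cite[Theorem 15.5]{Mats} gives
$$
\height\mathfrak P+e\le\height(\pp/\pp')+c(\qq').
$$
If $\pp\ne\pp'$ then $\height\mathfrak P\ge1$. Whether or not $\pp=\pp'$, it follows that $\delta(\qq)\le\delta(\qq')$. Every minimal prime of a subring is a contraction, whence the claim on subalgebras. The other two claims are clear.

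(b) Grade $E'$ by $\ZZ^r/\ZZ\deg m$. Ratios of elements of equal degree lie in $K(0)(m)$, so $c(0)$ does not increase. Moreover, $\dim R\langle m\rangle=\dim R$ \cite[Ch.~IV, \S1]{Lam}. Now divide by the torsion.
\end{proof}

\section{Excision}\label{Excision}

Call an ideal $J\subset L$ \emph{divisible} if every finite subset of $J$ lies in $zJ$ for some $z\in J$ that acts injectively on $J$. Let $X_n(J)\subset X_n(L)$ be formed by the matrices congruent to $1$ modulo $J$. It depends only on the nonunital ring $J$.

The next statement is an unstable counterpart of the excision theorem of Suslin and Wodzicki for rings with a factorization property \cite{SW}.

\begin{theorem}\label{excision}
For $J$ divisible and $n\ge2$, the map
$$
X_n(J)\to\fib\big(X_n(L)\to X_n(L/J)\big)
$$
is $(n-2)$-connected.
\end{theorem}

Put $\bar L=L/J$. For partial orders $\sigma,\omega$ on $N$, let $T^\omega_\sigma$ be the group of elements of $T^\omega(L)$ that reduce into $T^\sigma(\bar L)$. Then $X_\sigma=\bigcup_\omega\B T^\omega_\sigma$ is the preimage of $\B T^\sigma(\bar L)$ in $X_N(L)$.

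Given two indices, called $1$ and $2$, let $X^0_\sigma$ be the union over those $\omega$ for which $1<_\omega2$. It contains $\B T^\omega_\sigma$ whenever $2\not<_\omega1$.

\begin{lemma}[Root elimination]\label{root}
If $2$ is maximal for $\sigma$, then $X^0_\sigma\to X_\sigma$ is $(|N|-2)$-connected.
\end{lemma}

\begin{proof}
We induct on $n=|N|$. For $n=2$ both spaces are connected, so let $n\ge3$. Put $K=N\setminus\{1,2\}$. For $\{1,2\}\subset S\subset N$, let $Y_0(S)\subset Y(S)$ be the intersections of $X_\sigma^0\subset X_\sigma$ with $\B\GL_S(L)$. Let $\phi(S)$ be the fibre of this inclusion over the base point.

For $I$ disjoint from $S$, the projection $Y(S\cup I)^{(I)}\to Y(S)$ is pulled back from a surjection of groups, so it is a Kan fibration. The preimage of $Y_0(S)$ is $Y_0(S\cup I)^{(I)}$. Hence the projection induces an equivalence
\begin{equation}\label{same-fibre}
\fib\big(Y_0(S\cup I)^{(I)}\to Y(S\cup I)^{(I)}\big)\simeq\phi(S).
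\end{equation}

\emph{Step 1.} Let $r(g)$ be the row of $g-1$ with index $2$. Its entries lie in $J$, because $2$ is maximal. For $z\in J$ acting injectively on $J$, the condition that these entries lie in $zJ$ defines subgroups of the $T_\sigma^\omega$. Let $\phi_z(S)$ be the analogue of $\phi(S)$ for these subgroups. Then $\phi(S)$ is the filtered colimit of the $\phi_z(S)$.

We claim that, for $j\in K$, the transformation $\phi_z(S)\to\phi(S\cup j)$ of functors of $S\subset N\setminus j$ factors through the base point.

Let $\theta(g)$ be obtained from $g\oplus1$ by adding $r(g)/z$ to the row with index $j$. Since $r(gg')=r(g)g'+r(g')$, the map $\theta$ is a homomorphism into $G_{\{j\}}$. It has the same projection to $\GL_S(L)$ as $g\mapsto g\oplus1$. By (\ref{same-fibre}), the two maps induce the same transformation $\phi_z(S)\to\phi(S\cup j)$.

Let $u$ be the elementary matrix with entry $-z$ in position $(2,j)$. Given $\omega$ on $S$, define $\omega'$ on $S\cup j$ by placing $j$ above all $i\le_\omega2$ and below all $i>_\omega2$. For $g\in T^\omega_\sigma$, both $u$ and $\theta(g)$ lie in $T^{\omega'}_\sigma$. If $2\not<_\omega1$ then $2\not<_{\omega'}1$. So conjugation by $u$ is a homotopy of maps of pairs from $\theta$ to $u\theta u^{-1}$. It is natural in $S$ and moves the base point inside $Y_0(\{1,2,j\})$.

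By construction, $\theta(g)$ fixes the covector $\be_2^*-z\be_j^*=\be_2^*u$. Hence $r(u\theta(g)u^{-1})=0$, and $u\theta u^{-1}$ takes all its values in $Y_0(S\cup j)$. This proves the claim.

\emph{Step 2.} For $\emptyset\ne D\subset K$, every map from a finite complex to $\phi^D(N)$ becomes null-homotopic in $\phi(N)$.

For $|D|=1$ this follows from Step 1. Let $D=D'\cup j$ with $j\notin D'\ne\emptyset$. By (\ref{pushout}), the given map factors, for some $z$, through
$$
\phi^{D'}(N)\cup_{\phi_z^{D'}(N\setminus j)}\phi_z(N\setminus j).
$$
By Step 1, the map from this space to $\phi(N)$ factors through $\phi^{D'}(N)\cup_**=\phi^{D'}(N)$. Now induct on $|D|$.

\emph{Step 3.} Write $Y=Y(N)$, $Y_0=Y_0(N)$ and $Q=\phi^K(N)$, and let $C$ denote the cone. Let $\emptyset\ne I\subset K$. By (\ref{same-fibre}) and Ganea's theorem \cite{Ganea}, the fibre of
$$
Y_0^{(I)}\cup C\phi(N\setminus I)\to Y^{(I)}
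$$
is the join of $\phi(N\setminus I)$ with $\Omega Y^{(I)}$. By induction $\phi(N\setminus I)$ is $(n-|I|-3)$-connected, so this map is $(n-|I|-1)$-connected. Take the homotopy colimit over $I$ and attach $Y_0$. We get an $(n-2)$-connected map
$$
Y_0\cup CQ\to Y_0\cup\bigcup_{j\in K}Y^{(j)}=\bigcup_{j\ne2}Y^{(j)}.
$$
By Lemma \ref{join}, $Y_0\cup CQ\to Y$ is $(n-2)$-connected too.

For a finite subcomplex $Q'\subset Q$, Step 2 shows that $Y_0\cup CQ'\to Y$ is homotopic, relative to $Y_0$, to a map into $Y_0$. Every sphere or disc in $Y_0\cup CQ$ lies in some $Y_0\cup CQ'$. Hence $\pi_pY_0\to\pi_pY$ is surjective for $p\le n-2$ and injective for $p\le n-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{excision}]
Put $\Phi_\sigma=\fib(X_\sigma\to\B T^\sigma(\bar L))$. For the discrete order this is $X_n(J)$. We first show that $\Phi_{\sigma'}\to\Phi_\sigma$ is $(n-2)$-connected whenever $\sigma'\subset\sigma$.

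Let $\sigma$ be nondiscrete. Name the indices so that $2$ is maximal and covers $1$, and let $\sigma'$ be $\sigma$ without the relation $1<2$. If $1<_\omega2$, the $(1,2)$-entry gives isomorphisms
$$
T^\omega_\sigma/T^\omega_{\sigma'}\cong T^\sigma(\bar L)/T^{\sigma'}(\bar L)\cong\bar L.
$$
So $\B T^\omega_{\sigma'}$ is the pullback of $\B T^\omega_\sigma$ to $\B T^{\sigma'}(\bar L)$. Taking the union over these $\omega$, we see that $X^0_{\sigma'}\to\B T^{\sigma'}(\bar L)$ and $X^0_\sigma\to\B T^\sigma(\bar L)$ have the same fibre. By Lemma \ref{root}, its maps to $\Phi_{\sigma'}$ and $\Phi_\sigma$ are $(n-2)$-connected. Hence so is $\Phi_{\sigma'}\to\Phi_\sigma$.

By iteration, all maps $X_n(J)\to\Phi_\sigma$ are $(n-2)$-connected. The case of arbitrary $\sigma'\subset\sigma$ follows.

Choose a Kan fibration $\mathcal P\to X_n(\bar L)$ with $\mathcal P$ contractible. Let $\mathcal C$ be the category of pairs $(\sigma,x)$, where $x$ is a simplex of $\mathcal P$ over $\B T^\sigma(\bar L)$. Then $\B\mathcal C\simeq\mathcal P$. Send $(\sigma,x)$ to the fibre of $X_\sigma\to\B T^\sigma(\bar L)$ over $x$. The homotopy colimit of this functor is $X_n(L)\times_{X_n(\bar L)}\mathcal P$, and Lemma \ref{theoremB} applies.
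\end{proof}

\begin{corollary}\label{square}
Assume $L\to L'$ maps a divisible ideal $J$ isomorphically onto an ideal of $L'$. Let $n\ge3$ and $\bv\in\Um_n(L)$. Then $X_n$ sends the square of rings $L,L',L/J,L'/J$ to an $(n-2)$-cartesian square, and $F_n(-,\bv)$ sends it to an $(n-3)$-cartesian square.
\end{corollary}

\begin{proof}
The claim on $X_n$ follows from Theorem \ref{excision}, also for $n=2$. The square of sets $\Um_n$ is cartesian, so the square of spaces $U_n$ is $(n-2)$-cartesian. The space $X_n(L)^{(1)}$ is fibred over $X_{n-1}(L)$ with fibre $\B(L^{n-1})$, and these fibres form a cartesian square. So the square of spaces $X_n^{(1)}$ is $(n-3)$-cartesian. Now take the fibres of $X_n^{(1)}\to U_n$.
\end{proof}

\section{Radical ideals}\label{Radical}

We need a relative form of Theorem \ref{Suslin}. As in \cite{Suslin-Stability}, we cover a Volodin space by the stabilizers of basis vectors.

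\begin{theorem}\label{radical}
If $J$ lies in the Jacobson radical of $L$, then the fibre of $F_n(L)\to F_n(L/J)$ over the base point is $(n-3)$-connected.
\end{theorem}

\begin{proof}
Put $\rho(S)=\fib(V_S(L)\to V_S(L/J))$. We prove, by induction on $|N|$, that $\rho^K(N)\to\rho(N)$ is $q$-connected for $q=|N|-2$ and all $\emptyset\ne K\subset N$. The case $|K|=1$ is the theorem. There is nothing to prove for $|N|=1$, so let $q\ge0$.

\emph{Step 1.} For distinct $i,j\notin S$ there is a map $\rho(S\cup i)\to\rho(S\cup j)$, under $\rho(S)$ and over $\rho(S\cup\{i,j\})$, natural in $S$.

It is enough to construct such a map for $V$, naturally in $S$ and in the ring. Let $u_1=u_3$ and $u_2$ be the elementary matrices with entries $1$ at $(i,j)$ and $-1$ at $(j,i)$, respectively. Put $w=u_1u_2u_3$. Consider the maps $V_{S\cup i}\to V_{S\cup\{i,j\}}$ that send $g$ to
$$
g,\quad u_1g,\quad u_1u_2g,\quad wg,\quad wgu_3^{-1},\quad wgu_3^{-1}u_2^{-1},\quad wgw^{-1}.
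$$
The last one lands in $V_{S\cup j}$.

Consecutive maps are contiguous, i.e., the two images of a simplex span a simplex. For the first three pairs, $g^{-1}u_ag$ differs from $1$ only in column $j$ or only in row $j$. So we can put $j$ at the top or the bottom of the order. For the last three pairs, let $j$ have the same relations as $i$ with the elements of $S$. The resulting triangular group is normalized by $\GL_{\{i,j\}}$, and we may still add either relation between $i$ and $j$.

Contiguous maps are naturally homotopic. On $V_S$, the second half of the resulting homotopy retraces the first, so it contracts naturally to the constant homotopy.

\emph{Step 2.} For $j\notin K\ne\emptyset$, the map $\rho^K(N)\to\rho^{K\cup j}(N)$ is $(q-1)$-connected, by (\ref{pushout}) and induction. We show that it has a retraction over $\rho(N)$.

Choose $i\in K$ and put $K'=K\setminus i$, $S=N\setminus\{i,j\}$. For $D\subset\{i,j\}$ put
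$$
\Pi(D)=\rho^{K'}(N)\cup_{\rho^{K'}(S\cup D)}\rho(S\cup D).
$$
Our map is $\Pi(j)\to\Pi(j)\cup_{\Pi(\emptyset)}\Pi(i)$. Step 1 gives a map $\Pi(i)\to\Pi(j)$ under $\Pi(\emptyset)$ and over $\Pi(\{i,j\})=\rho(N)$, whence the retraction.

Consequently, all maps $\rho^{K_1}(N)\to\rho^{K_2}(N)$ with $\emptyset\ne K_1\subset K_2$ induce $(q-1)$-equivalences on the fibres over $\rho(N)$.

\emph{Step 3.} Let $X=X_N(L)$, and let $Z$ be the preimage of $X_N(L/J)$ in $\B\GL_N(L)$. The maps $\GL_S(L)\to\GL_S(L/J)$ are surjective. Arguing as for (\ref{same-fibre}), we get
$$
\fib(X^{(I)}\to Z^{(I)})\simeq\rho(N\setminus I),
$$
naturally in $I\subset N$.

Every lift of an invertible matrix over $L/J$ is invertible, so Lemma \ref{join} applies to $Z$. Choose a Kan fibration $\mathcal P\to Z$ with $\mathcal P$ contractible. Then the preimage $W\subset\mathcal P$ of $\bigcup_jZ^{(j)}$ is $q$-connected.

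Let $\mathcal C$ be the opposite of the category of simplices of $W$. For $x\in\mathcal C$, let $K(x)$ be the set of $j$ such that $x$ lies over $Z^{(j)}$. This set grows along the arrows of $\mathcal C$. Put
$$
\Phi(x)=\hocolim_{\emptyset\ne I\subset K(x)}\fib_x\big(X^{(I)}\to Z^{(I)}\big).
$$
Every partial order has a minimal element, so $X=\bigcup_jX^{(j)}$. Interchanging the colimits over $x$ and $I$ gives
$$
\hocolim_{\mathcal C}\Phi\simeq\hocolim_{I\ne\emptyset}X^{(I)}\times_Z\mathcal P\simeq X\times_Z\mathcal P\simeq\rho(N).
$$
The spaces $Z^{(I)}$ are connected. So an arrow $\Phi(x)\to\Phi(y)$, together with its map to the colimit, is equivalent to $\rho^{K(x)}(N)\to\rho^{K(y)}(N)\to\rho(N)$. By Step 2, Lemma \ref{theoremB} applies. At a vertex $x$ it shows that $\rho^N(N)\to\rho(N)$ is $q$-connected. Step 2 extends this to all $K\ne\emptyset$.
\end{proof}

\section{Patching}\label{Patching}

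A homomorphism $B\to B'$ is an \emph{analytic isomorphism along} $h\in B$ if $h$ acts bijectively on its kernel and cokernel. Then $B/h^eB=B'/h^eB'$ for all $e$, the two rings have the same $h$-power torsion, and $B=B'\times_{B'_h}B_h$.

A \emph{patching square} $(B,B',A,A')$ consists of:
\begin{enumerate}[\rm$\centerdot$]
\item an analytic isomorphism $B\to B'$ along $h$, where $B$ is a subring of a Noetherian ring,
\item a $B$-subalgebra $A\subset B_h$,
\item the $B'$-subalgebra $A'\subset B'_h$ generated by the image of $A$.
\end{enumerate}

\begin{proposition}\label{patching}
For a patching square and $n\ge3$:
\begin{enumerate}[\rm(a)]
\item $\E_n(A')$ is the product of the images of $\E_n(A)$ and $\E_n(B')$;
\item for $\bv\in\Um_n(B)$ and any base point in $F_n(A,\bv)$, the map
$$
\fib\big(F_n(B,\bv)\to F_n(A,\bv)\big)\to\fib\big(F_n(B',\bv)\to F_n(A',\bv)\big)
$$
is an $(n-4)$-equivalence.
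\end{enumerate}
\end{proposition}

\begin{proof}
Let $B^\natural=\varinjlim_e\prod_{i\ge e}B$ be the ring of germs of sequences in $B$. Let $J\subset B^\natural$ be the ideal of sequences that tend to $0$ in the $h$-adic topology.

The $h$-power torsion of $B$ has bounded exponent, so $h$ acts injectively on $h^eB$ for large $e$. It follows that $h$ acts bijectively on $J$, and that every sequence $(h^{\nu(i)})_i$ acts injectively on $J$. Letting $\nu(i)\to\infty$ slowly, we see that $J$ is divisible.

Let $A^\natural\subset(B^\natural)_h$ be the $B^\natural$-subalgebra generated by $A$. It contains $J$ as an ideal. Make the same constructions for $B'$ and $A'$. Since $B/h^eB=B'/h^eB'$ for all $e$, we have $B^\natural/J=B'^\natural/J'$. Therefore also $A^\natural/J=A'^\natural/J'$.

Let $f$ be the map in (b) and $f^\natural$ be its analogue for the rings of germs. By Corollary \ref{square}, the source and target of $f^\natural$ have compatible $(n-3)$-connected maps to
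$$
\fib\big(F_n(B^\natural/J,\bv)\to F_n(A^\natural/J,\bv)\big).
$$
So $f^\natural$ is an $(n-4)$-equivalence.

Now $f^\natural$ is the filtered colimit of the analogous maps $f_e$ built from $\prod_{i\ge e}B$. The diagonal and a coordinate projection make $f$ a retract of each $f_e$. A point, a preimage of a class, or an equality of two classes that exists for $f^\natural$ exists for some $f_e$, and projects to one for $f$. This proves (b).

The same argument for $X_n$ gives an $(n-3)$-equivalence. On components it is a bijection
$$
\pi_1X_n(A)/\operatorname{Im}\pi_1X_n(B)\to\pi_1X_n(A')/\operatorname{Im}\pi_1X_n(B').
$$
As $\pi_1X_n$ maps onto $\E_n$, (a) follows.
\end{proof}

From now on we fix integers $\delta\ge1$, $n$ and $k$ with $-1\le k\le n-\delta-3$. In particular, $k\le n-4$. Consider the pointed set
$$
\pi(A)=\begin{cases}\Um_n(A)/\E_n(A),&k=-1,\\ \pi_kF_n(A),&k\ge0.\end{cases}
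$$
The functor $\pi$ commutes with filtered colimits. We call $A$ \emph{good} if $\pi(A)$ is trivial.

If $A$ is good for all such $n$ and $k$, then Theorem \ref{main}(a) holds for $A$. Moreover, $V_n(A)\to V_{n+1}(A)$ is then $(n-\delta-1)$-connected, because left translation by $\GL_n(A)$ identifies the fibres over the various components. This is Theorem \ref{main}(b). So our task is to prove that the algebras in question are good.

For an ideal $J$ of an $R$-algebra, $R\oplus J$ is the $R$-algebra obtained by adjoining a unit to $J$.

\begin{proposition}\label{rules}
In {\rm(c)}, {\rm(e)} and {\rm(f)}, let $A$ be a subring of a Noetherian ring.
\begin{enumerate}[\rm(a)]
\item If $\sr A\le\delta+1$ then $A$ is good.
\item For a patching square, an element of $\pi(A)$ or of $\pi(B')$ that dies in $\pi(A')$ comes from $\pi(B)$.
\item Let $\Sigma,T\subset A$ be multiplicative sets with $Af+Ag=A$ for all $f\in\Sigma$, $g\in T$. If $\sr\Sigma^{-1}A\le\delta+1$ and $\sr(\Sigma T)^{-1}A\le\delta$, then $\pi(A)\to\pi(T^{-1}A)$ has trivial kernel.
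\item If $J$ lies in the Jacobson radical, then $\pi(A)\to\pi(A/J)$ has trivial kernel.
\item \emph{(Milnor patching)} Let $A$ be an algebra over a Noetherian ring $R$ and $J\subset A$ be an ideal. If $A/J$ and $R\oplus J$ are good, so is $A$.
\item \emph{(Quillen patching)} Let $A=A_0\oplus A_1\oplus\cdots$ with $A_0$ good. An element of $\pi(A)$ that dies in $\pi(A_\mu)$ for all maximal ideals $\mu\subset A_0$ is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) This is Theorem \ref{Suslin}.

(b) Let $k\ge0$. An element of $\pi(B')$ that dies in $\pi(A')$ lifts to $\pi_k$ of the second fibre in Proposition \ref{patching}(b), and hence to $\pi_k$ of the first. For an element of $\pi(A)$, the obstruction to coming from $\pi(B)$ lies in $\pi_{k-1}$ of the first fibre; for $k=0$ it is the emptiness of the fibre over that element. In both cases it is detected in the second fibre.

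Let $k=-1$. By Proposition \ref{patching}(a), after an elementary transformation the given row agrees over $A'$ with a unimodular row over the other one of the rings $A,B'$. The two rows glue to a row over $B$. It is unimodular over $B_h$ and over $B/hB$, and hence over $B$.

(c) The map $A\to\Sigma^{-1}A$ is an analytic isomorphism along each $g\in T$. By Theorem \ref{Suslin}, the fibres of $F_n(\Sigma^{-1}A,\bv)\to F_n((\Sigma T)^{-1}A,\bv)$ are $k$-connected. By Proposition \ref{patching}(b) and passage to the colimit over $g$, so are the fibres of $F_n(A,\bv)\to F_n(T^{-1}A,\bv)$. This gives the claim, including the case $k=-1$.

(d) For $k\ge0$ use Theorem \ref{radical}. For $k=-1$, lift the elementary transformations; this makes the first entry a unit.

(e) By (d), an element $x\in\pi(A)$ dies over $(1+J)^{-1}A$, and so over $A_h$ for some $h\in1+J$. This $h$ acts as the identity on the kernel and cokernel of $R\oplus J\to A$. By (b), $x$ comes from $R\oplus J$.

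(f) For $k=-1$ this is \cite[Proposition 4.2]{Gub}. For $k\ge0$ we follow Quillen's argument \cite{Quillen}.

Let $B$ be a subring of a Noetherian ring and $s\in B$. Suppose $\xi(y)\in\pi(B[y])$ is trivial at $y=0$ and over $B_s[y]$. The colimit of the substitutions $y\mapsto sy$ is $B'=B\oplus yB_s[y]$, and $B\to B'$ is an analytic isomorphism along $s$. By (b), the image of $\xi$ in $\pi(B')$ comes from $B$, so it is trivial. Thus $\xi(s^ey)$ is trivial for large $e$.

Write $\pi=G/H$ for group-valued functors $H\subset G$. For $k\ge1$ take $H=1$. For $k=0$, take for $G$ the stabilizer of $\be$ in $\pi_1X_n$ and for $H$ the image of $\pi_1X_n^{(1)}$.

Let $x(t)$ be the image of the given element under $A\to A[t]$, $\sum a_i\mapsto\sum a_it^i$. Let $g(t)\in G(A[t])$ represent it. Each $\mu$ misses some $s\in A_0$ such that $x(t)$ dies over $A_s[t]$. Apply the above to $B=A[t]$ and the class of $g(t)^{-1}g(t+y)$. We get $x(t+s^ey)=x(t)$. The elements $a\in A_0$ with $x(t+ay)=x(t)$ form an ideal, which is therefore $A_0$. So $x(1)=x(0)$, and $x(0)$ comes from $A_0$.
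\end{proof}

\section{Monic polynomials}\label{Monic}

The multiplicative sets in the next lemma, and the use of Nakayama's lemma, come from the classical proofs of Horrocks' theorem; see \cite[Ch.~IV]{Lam}.

\begin{lemma}\label{rank-one}
Let $(R,\mu)$ be local, $T\subset R[t]$ be the set of monic polynomials, and $\Sigma=1+\mu R[t]$. Then $C=(\Sigma T)^{-1}R[t]$ has stable rank $1$.
\end{lemma}

\begin{proof}
We must show that units lift from every quotient of $C$. Clearing denominators, we are given an ideal $\fb\subset R[t]$ and a congruence $ab\equiv fg\bmod\fb$, with $f\in\Sigma$ and $g\in T$. We need a unit of $C$ congruent to $a$. A bar will denote reduction modulo $\mu$.

Assume $\bar\fb\ne0$. Choose a monic $p$ of positive degree, congruent modulo $\fb$ to some $p_1\in\mu R[t]$. For large $e$ the polynomial $g'=a+p^eg$ is monic, and $fg'\equiv a(f+p_1^eb)$. Since $f+p_1^eb\in\Sigma$, we are done.

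Assume $\bar\fb=0$. Then $\bar a\bar b=\bar g$. Put $e=\deg\bar a$. By Nakayama's lemma, the finite $R$-module $R[t]/(a,g,\fb)$ is generated by $1,\ldots,t^{e-1}$. So $(a,g,\fb)$ contains a monic $g'$ of degree $e$, and $fg'\equiv ab'$ for some $b'$. Comparing degrees, we see that $\bar b'$ is a nonzero constant. Hence $b'$ is a unit of $C$, and $a\equiv fg'/b'$.
\end{proof}

\begin{proposition}\label{Horrocks}
Let $R$ be Noetherian. Let $E_0=R\cdot1+I$ be a Noetherian $R$-algebra, complete with respect to the ideal $I$. Let $E$ be a finite $E_0[t]$-algebra such that $R[t]$ maps onto $D=(E/IE)_{\rm red}$. Assume one of the following:
\begin{enumerate}[\rm(i)]
\item $R$ is local;
\item the image of $R$ in $D$ has dimension $\le\delta-1$.
\end{enumerate}
Then $\pi(E)\to\pi(T^{-1}E)$ has trivial kernel, where $T$ is the set of monic polynomials in $E_0[t]$.
\end{proposition}

\begin{proof}
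In case (i) put $\nn=I+\mu E_0$, where $\mu$ is the maximal ideal of $R$. In case (ii) put $\nn=I$. Then $\nn$ lies in the Jacobson radical of $E_0$. So every element of $\Sigma=1+\nn E_0[t]$ is comaximal with every element of $T$. We check the two bounds in Proposition \ref{rules}(c).

The ideal $\nn$ lies in the Jacobson radical of $\Sigma^{-1}E_0[t]$, and hence in that of $\Sigma^{-1}E$. So $\sr\Sigma^{-1}E=\sr D/\nn D$. In both cases $\dim D/\nn D\le\delta$, which gives the first bound.

Let $f\in\Sigma$, $g\in T$ and $a\in IE_0[t]$. By Hensel's lemma \cite[Ch.~III, \S4.3]{Bourbaki}, the comaximal factorization of $fg+a$ modulo $I$ lifts. That is, $fg+a=f'g'$ with $g'$ monic and $f'\equiv f\bmod I$. Therefore $I$ lies in the Jacobson radical of $(\Sigma T)^{-1}E_0[t]$, and hence in that of $(\Sigma T)^{-1}E$. So
$$
\sr(\Sigma T)^{-1}E=\sr(\Sigma T)^{-1}D.
$$
In case (i), the ring on the right is a quotient of the ring in Lemma \ref{rank-one}. In case (ii), it is a quotient of $\bar R\langle t\rangle$, where $\bar R$ is the image of $R$, so its dimension is at most $\delta-1$. In both cases its stable rank is at most $\delta$.
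\end{proof}

\section{Pyramidal descent}\label{Descent}

We prove the following statement by induction on $r$:
\begin{enumerate}
\item[$(*_r)$] for every Noetherian ring $R$, every $\ZZ^r$-graded $R$-algebra $A$ with $\delta(A)\le\delta$ is good.
\end{enumerate}
This implies Theorem \ref{main}. Indeed, by Lemma \ref{delta}(a) we may pass to finitely generated graded subalgebras, and then make the grading group finitely generated and free.

We may always replace $R$ by its image in $A$, and then $\dim R\le\delta$. For $r=0$ and $A$ finitely generated, the dimension inequality gives $\dim A\le\delta$. So $(*_0)$ holds. In the rest of the section, $r\ge1$ and $(*_{r-1})$ is assumed.

\subsection{Cutting off a pyramid}\label{Cutting}
Let $A\supset R$ be a $\ZZ^r$-graded domain with $\delta(A)\le\delta$. Assume it is generated by nonzero homogeneous elements $a_1,\ldots,a_l$, $l\ge2$, whose degrees generate $\ZZ^r$. Let $w:\RR^l\to\RR^r$ be the linear map with $w(u)=\deg a^u$ for $u\in\ZZ_+^l$.

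A \emph{polytope} will mean a rational polytope of dimension $l-1$ inside the standard simplex of $\RR^l$. For a polytope $P$ we consider two graded subalgebras of $A$:
\begin{enumerate}[\rm$\centerdot$]
\item $A[P]$ is spanned over $R$ by the $a^u$ with $u\in\ZZ^l\cap\RR_+P$;
\item $A(P)$ is spanned over $R$ by the $a^u$ with $u\in\ZZ^l\cap\RR_+\inte(P)$, including $u=0$.
\end{enumerate}
The first is finitely generated, by Gordan's lemma. For the whole simplex, the second equals $R+a_1\cdots a_lA$. We call $P$ \emph{positive} if $w$ has no zero on $\inte(P)$.

A \emph{pyramidal decomposition} is a representation $P=\Delta\cup\Gamma$ by polytopes, where $\Delta$ is a pyramid with base $\Delta\cap\Gamma$.

\begin{proposition}[Pyramidal descent]\label{descent}
Let $P=\Delta\cup\Gamma$ be a pyramidal decomposition. If $R$ is local or $P$ is not positive, then $\pi(A(\Gamma))\to\pi(A(P))$ is surjective.
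\end{proposition}

\begin{proof}
Let $x\in\pi(A(P))$. Shrink $P$ by a homothety, centered at a rational point of $\inte(\Gamma)$ where $w\ne0$, with rational ratio close to $1$. We get a decomposition $P'=\Delta'\cup\Gamma'$ such that:
\begin{enumerate}[\rm$\centerdot$]
\item $P'\subset\inte(P)$ and $\Gamma'\subset\inte(\Gamma)$;
\item $x$ comes from some $x'\in\pi(A[P'])$;
\item $w$ does not vanish at the apex of $\Delta'$;
\item $P'$ is not positive if $P$ is not.
\end{enumerate}

Put $E=A[P']$ and $E_0=A[\Gamma']$. Let $I\subset E_0$ be the ideal generated by the $a^u$ with $0\ne u\in\ZZ^l\cap\RR_+\Gamma'$. Let $m=a^v$, where $v$ is the primitive lattice vector on the ray through the apex.

Every $u\in\ZZ^l\cap\RR_+P'$ has a positive multiple in $\ZZ_+v+(\ZZ^l\cap\RR_+\Gamma')$. Hence $E$ is finite over $E_0[m]$, and $a^u$ is nilpotent modulo $IE$ unless $u\in\ZZ_+v$. Thus $R[m]$ maps onto $D=(E/IE)_{\rm red}$.

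Let $\hat E_0$ be the $I$-adic completion of $E_0$, and put $\hat E=E\otimes_{E_0}\hat E_0$. We claim that Proposition \ref{Horrocks} applies to $\hat E$, with $t\mapsto m$. This is clear if $R$ is local. It is also clear if $c(0)\ge1$ for the zero ideal of $A$, because then $\dim R\le\delta-1$.

In the remaining case, $c(0)=0$ and there is a lattice vector $0\ne u\in\RR_+P'$ with $w(u)=0$. The element $a^u$ is nonzero and algebraic over $R$. So it divides, in $E$, a nonzero element of $R$. Since $u\notin\ZZ_+v$, that element vanishes in $D$. Hence condition (ii) holds, and the claim is proved.

By Lemma \ref{delta}(b) and $(*_{r-1})$, the class $x'$ dies over $E\otimes_{R[m]}R\langle m\rangle$. By Proposition \ref{Horrocks}, it dies over $\hat E$.

Now put $B=A(\Gamma)$ and $h=a^u$ for a lattice vector $0\ne u\in\RR_+\inte(\Gamma)$. Then $A(P)\subset B_h$. Let $B'$ be the $h$-adic completion of $B$. Since $h$ is a nonzerodivisor, $B\to B'$ is an analytic isomorphism along $h$. We get a patching square $(B,B',A(P),A')$.

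Each generator of $I$ has a power in $hB$, because $\Gamma'\subset\inte(\Gamma)$. So $E_0\to B'$ extends to $\hat E_0$, and $E\to A'$ factors through $\hat E$. Thus $x$ dies over $A'$, and Proposition \ref{rules}(b) finishes the proof.
\end{proof}

\subsection{Reaching a polynomial extension}
We keep the notation of Section \ref{Cutting}. The combinatorial input is the following result of Gubeladze \cite[Lemma 2.8]{Anderson}, recalled in \cite[\S8.2]{Gub}.

\begin{lemma}\label{sequence}
For a polytope $P$ and a nonempty open subset $\mathcal U\subset\inte(P)$, there are polytopes $P=P_1,\ldots,P_e$ inside $P$, with $P_e\subset\mathcal U$, such that for each $i<e$ either $P_i\subset P_{i+1}$ or there is a pyramidal decomposition $P_i=\Delta_i\cup P_{i+1}$.
\end{lemma}

\begin{lemma}\label{target}
Assume $r\ge2$ or $P$ is not positive. Then there is a simplex $P_0\subset\inte(P)$ of dimension $l-1$ such that $A[P_0]$ is good.
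\end{lemma}

\begin{proof}
By the assumption, there is a surjection $\lambda:\ZZ^r\to\ZZ$ such that $\lambda w$ has a zero in $\inte(P)$. A nonempty open cone in the span of a lattice contains a basis of that lattice. So $\RR_+\inte(P)$ contains a basis $u_1,\ldots,u_{l-1}$ of $\ZZ^l\cap\ker\lambda w$. Choose $u_l\in\ZZ^l$ with $\lambda w(u_l)=1$. After adding a large multiple of $u_1$, it also lies in this cone.

Let $\RR_+P_0$ be spanned by the basis $u_1,\ldots,u_l$ of $\ZZ^l$. Then $A[P_0]=E[y]$, where $E=R[a^{u_1},\ldots,a^{u_{l-1}}]$ and $y=a^{u_l}$. The $\lambda$-grading shows that $y$ is a variable over $E$.

The rings $E$ and $E[y]\otimes_{R[y]}R\langle y\rangle$ are good, by $(*_{r-1})$ and Lemma \ref{delta}. So every $x\in\pi(E[y])$ dies over $E_\mu\langle y\rangle$, for each maximal ideal $\mu\subset E$. By Proposition \ref{Horrocks}(i), with base ring $E_\mu$ and $I=0$, it dies over $E_\mu[y]$. By Proposition \ref{rules}(f), it is trivial.
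\end{proof}

\begin{proposition}\label{interior}
The ring $A(P)$ is good for every polytope $P$.
\end{proposition}

\begin{proof}
\emph{Case 1: $(R,\mu)$ is local, $r=1$, and $P$ is positive.} Let $E\subset A(P)$ be a finitely generated graded subalgebra. A minimal prime $\qq$ over $\mu E$ is graded and has $\dim E/\qq\le c(\qq)+1\le\delta$. A prime not containing $\mu E$ has height at most $(\dim R-1)+(c(0)+1)\le\delta$, by the dimension inequality. So the spectrum of $E$ is a union of two subspaces of dimension $\le\delta$. Hence $\sr E\le\delta+1$, and $E$ is good.

\emph{Case 2: $R$ is local, and Case 1 does not apply.} Take $P_0$ from Lemma \ref{target} and apply Lemma \ref{sequence} to $\mathcal U=\inte(P_0)$. By Proposition \ref{descent}, every element of $\pi(A(P))$ comes from $A(P_e)$. It is trivial, because $A(P_e)\subset A[P_0]\subset A(P)$.

\emph{Case 3: $R$ is arbitrary and $P$ is positive.} Some integral linear form is positive on $w(\inte(P))$. It gives a nonnegative grading of $A(P)$ with $R$ in degree $0$. Apply Proposition \ref{rules}(f) and the first two cases.

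\emph{Case 4: $R$ is arbitrary and $P$ is not positive.} Proceed as in Case 2. Proposition \ref{descent} applies as long as $P_i$ is not positive. If we meet a positive $P_i$, Case 3 ends the argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove $(*_r)$ for a finitely generated $A\ne0$ containing $R$. By Noetherian induction, we may assume that $A/J$ is good for every nonzero graded ideal $J$.

Choose a nonzero homogeneous element $h$ whose annihilator $\qq$ is maximal among the annihilators of such elements. Then $\qq$ is a graded prime. If $h^2=0$, apply Proposition \ref{rules}(d) to $hA$.

Otherwise $h\notin\qq$. Choose homogeneous elements $a_1=h,a_2,\ldots,a_l\notin\qq$, $l\ge2$, that generate $\bar A=A/\qq$. Put $J=a_1\cdots a_lA$. Since $hA\cap\qq=0$, the ideal $J$ maps isomorphically onto its image $\bar J\subset\bar A$. Let $\bar R$ be the image of $R$ in $\bar A$. The ring $\bar R+\bar J$ is good. This follows from Proposition \ref{interior} if the degrees of the $a_i$ generate a group of rank $r$, and from $(*_{r-1})$ if they do not.

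The kernel of $R\oplus J\to\bar R+\bar J$ projects isomorphically onto an ideal $\mathfrak a\subset R$. The ring $R\oplus\mathfrak a$ is finite over $R$, so it has dimension $\le\delta$ and is good. By Proposition \ref{rules}(e), $R\oplus J$ is good. A second application shows that $A$ is good.
\end{proof}

\section{Binomial algebras and projective modules}\label{Binomial}

A \emph{term} in a binomial algebra is the image of an element $at^u$ with $a\in R$. The argument below is modelled on the cellular decomposition of binomial ideals over a field \cite{ES}.

\begin{proof}[Proof of Theorem \ref{binomial}]
Passing to a filtered colimit, we may assume that $A\ne0$ has finitely many variables. By Noetherian induction, we may assume that $A/hA$ is good for every nonzero term $h$. Choose such an $h$ with maximal annihilator. If $h^2=0$, apply Proposition \ref{rules}(d).

Assume $h^2\ne0$ and put $\bar A=A/\Ann(h)$. By maximality, every term is either zero or a nonzerodivisor in $\bar A$. The terms of the second kind form a multiplicative set $W$ containing $h$. So $\bar A\subset W^{-1}A$, and $\pp=\ker(R\to\bar A)$ is prime.

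The ring $W^{-1}A$ is the quotient of $\kappa(\pp)[t_i^{\pm1}\mid t_i\in W]$ by the images of the defining binomials. Since it is not the zero ring, each nonzero image has the form $at^u-bt^v$ with $a,b\ne0$. Grade $W^{-1}A$ by the lattice of exponents modulo these differences $u-v$. Each component has dimension at most $1$ over $\kappa(\pp)$. Hence the graded subalgebra $\bar A$ has $\delta(\bar A)\le\max(d,1)$.

Since $\Ann(h^2)=\Ann(h)$, the ideal $J=hA$ maps isomorphically onto $h\bar A$. So $R\oplus J$ is a graded subalgebra of $R\times\bar A$, and it is good by Section \ref{Descent}. Proposition \ref{rules}(e) completes the proof.
\end{proof}

For a projective $A$-module $P$, let $\E(A\oplus P)$ be generated by the shears $(a,x)\mapsto(a+\phi(x),x)$ and $(a,x)\mapsto(a,x+ay)$, where $\phi\in P^*$ and $y\in P$. The passage from rows to projective modules uses a method of Lindel, in the form given to it in \cite{DK}.

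\begin{corollary}\label{cancellation}
Let $A$ and $\delta$ be as in Theorem \ref{main} or \ref{binomial}, and $P$ be a finitely generated projective $A$-module of constant rank $p>\delta$. Then $\E(A\oplus P)$ acts transitively on the unimodular elements of $A\oplus P$. In particular, $P$ is cancellative.
\end{corollary}

\begin{proof}
We may assume that $A$ is finitely generated and, in the graded case, that the grading group is free and $R\subset A$. Use the Noetherian inductions above, with the same element $h$. Shears lift from quotients. So a unimodular element $(a,x)$ can be made congruent to $(1,0)$ modulo any nonzero homogeneous element, or term.

Assume $h^2=0$ and $(a,x)\equiv(1,0)\bmod h$. Then $a$ is a unit. Shears allow us to change $x$ arbitrarily and to add any $h\phi(y)$ to $a$. These elements generate $hA$ additively, so we can reach $(1,0)$.

Assume $h^2\ne0$. Invert the homogeneous elements, or terms, outside $\Ann(h)$. We get a Laurent polynomial ring over an Artinian ring, over which $P$ is free \cite{Swan}. So, after replacing $h$ by a multiple with the same annihilator, there are maps $\alpha:A^p\to P$ and $\beta:P\to A^p$ with $\alpha\beta=h$ and $\beta\alpha=h$.

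Arrange that $a\in1+h^3A$ and $x=h^3x'$. Then $1\oplus\alpha$ sends $\bv=(a,h^2\beta(x'))$ to $(a,x)$. Hence $\bv$ is unimodular over $A$, and so over $R\oplus h^2A$. Theorem \ref{main} applies to the latter ring, which retracts onto $R$. Therefore $\bv=\epsilon\be$ with $\epsilon$ in the relative group $\E_{p+1}(A,h^2A)$.

This group lies in the group generated by the elementary matrices with off-diagonal entry in $hA$ \cite{Tits}. Number the coordinates $0,\ldots,p$. By the commutator relations, $\epsilon$ is a product of matrices $e_{i0}(b)$ and $e_{0i}(hb)$, $b\in A$. The map $1\oplus\alpha$ intertwines each of them with a shear.
\end{proof}

\begin{remark}\label{sharp}
Let $d\ge1$, and put
$$
R=\CC[u_0,\ldots,u_d]/(u_0+\cdots+u_d-1),\qquad A=R[x_j,y_j]_{0\le j\le d}/(x_jy_j-u_j).
$$
This algebra is binomial, and it is $\ZZ^{d+1}$-graded with $\delta(A)=d$. The row $(x_0,\ldots,x_d)$ is a homotopy equivalence from the space of complex points to $\CC^{d+1}\setminus0$. Rows in the orbit of $\be$ are null-homotopic, so (a) fails for $n=\delta+1$.

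The bound for surjectivity in (b) is optimal as well. Suslin's matrix of this row represents a generator of $\pi_{2d+1}\GL(\CC)$. Multiply its class in $K_1(A)$ by $i-1$ Laurent variables, which do not change $\delta$. We get an element of $K_i$ whose topological Chern class $c_{d+i}$ is nonzero. An element of $K_{i,n}$ defines a vector bundle of rank $n$ on the $i$-fold suspension. So our element does not come from $K_{i,d+i-1}$.
\end{remark}

Our methods do not address the splitting of free summands.

\medskip\noindent\emph{Question.} For $A$ and $\delta$ as in Theorem \ref{main}, does every projective $A$-module of rank $>\delta$ have a unimodular element?

\end{document}
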